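\documentclass{article}
\usepackage{amsfonts,amsmath,amsthm,amssymb,fullpage}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\def\cT{\mathcal{T}}
\def\cA{\mathcal{A}}
\def\Pr{\mathbb{P}}
\def\poly{\mathrm{poly}}

\title{Flips on triangulations of a surface: polynomial mixing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The flip walk on triangulations replaces a random edge by the other diagonal of the quadrilateral containing it.
We prove that, on every fixed closed orientable surface, the flip walk on triangulations with $n$ faces (loops and multiple edges allowed) mixes in time polynomial in $n$.
For the sphere, Budzinski proved a lower bound of order $n^{5/4}$, and a polynomial upper bound had remained open.
Our proof for the sphere rests on the decomposition along 3-connected components used in the enumeration of regular planar graphs, and on the exponent $-5/2$ in the number of rooted maps.
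Positive genus is reduced to the sphere by closing up a non-separating cycle, one edge at a time, along leftmost geodesics.
\end{abstract}

\section{Introduction and statement of results}

This paper is about the standard local Markov chain on triangulations of a surface, in which a random edge is flipped at each step.
The chain has been used to simulate two-dimensional quantum gravity since the 1980s \cite{KKM85}.
Budzinski \cite{Bud17} showed that on the sphere, with loops and multiple edges allowed, it needs at least order $n^{5/4}$ steps to mix.
To our knowledge no polynomial upper bound was known for this chain in any genus.
We prove one in every genus.

Our starting point is the scheme with which Noy, Requil\'e and Ru\'e count 4-regular planar graphs \cite{NRR19,NRR20}, and which goes back to Tutte and, for cubic graphs, to \cite{BKLM07}.
An object is written as a 3-connected core whose edges are replaced by networks, the problem is solved for the cores, and the solution is carried through the substitution.
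In \cite{NRR20} what is carried is a singular expansion.
Here it is a way of shrinking a random triangulation to nothing, by small modifications, without making any intermediate triangulation much more likely than it is under the Boltzmann weights.

Mixing of flips is an active subject.
For triangulations of a convex polygon, polynomial bounds were found in \cite{MT97,MRS97}; see \cite{AFST26} for recent progress.
The closest work to ours is that of Caraceni and Stauffer.
They proved polynomial mixing for flips on quadrangulations of the sphere \cite{CS20} (see also \cite{Car20}), and we take from them the plan of shrinking one map while growing another.
In \cite{CS23}, building on Luczak and Winkler \cite{LW04}, they constructed growth schemes for $2p$-angulations and \emph{simple} triangulations of the sphere, and announced polynomial mixing for those families.
We use their growth scheme for our cores.
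All of this concerns genus zero.
In fixed positive genus, Gross and \v{S}arkovi\'c \cite{GS26} prove polynomial mixing for a different chain, on the gluings of the sides of a polygon.

There are two obstacles.
The first is that networks contain cores, which contain networks, to an unbounded depth, and a polynomial loss at each level would be fatal.
Here the subexponential term $n^{-5/2}$ in the number of rooted maps is decisive.
It implies that networks of size at least $M$ have total weight $O(M^{-3/2})$.
In a triangulation of size $N$, all networks larger than $N^{3/4}$ can therefore be taken out at the cost of a \emph{constant} factor, and the losses form a product $N^{c}N^{4c/5}N^{16c/25}\cdots$, which is polynomial.

The second obstacle is the topology.
Non-separating cycles are typically long, and a triangulation cut along a long cycle is exponentially atypical.
We never open the cycle.
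Instead we shorten it by regluing two edges at a time, so that each intermediate triangulation, together with a few marks, determines the original one.
Cutting and regluing along leftmost geodesics is familiar from slice decompositions \cite{BG12} and from Bettinelli's bijections \cite{Bet14}, and lowering the genus by a surgery with boundedly many marks is in the spirit of Chapuy \cite{Cha10}.
What we add is that the surgery can be performed gradually.

\medskip

For $n$ even, let $\cT_{n,g}$ be the set of rooted triangulations with $n$ faces of the closed orientable surface of genus $g$, with loops and multiple edges allowed.
A step of the \emph{flip walk} chooses a uniform edge.
If its two sides lie in different triangles, the edge is replaced by the other diagonal of the quadrilateral they form; otherwise nothing happens.
When the root edge is flipped, the new edge becomes the root and is oriented by a fair coin.
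The transition matrix is symmetric, so the uniform distribution $\pi$ is stationary.
Our main result is the following.

\begin{theorem}\label{thm:main}
For every $g\ge0$ there is a constant $C$ such that the following holds for all sufficiently large even $n$.

(a) The eigenvalue $1$ of the flip walk on $\cT_{n,g}$ is simple, and all other eigenvalues have absolute value at most $1-n^{-C}$.

(b) For every starting triangulation and every $0<\varepsilon<1$, after $n^{C}(n+\log(1/\varepsilon))$ steps the walk is within $\varepsilon$ of $\pi$ in total variation.
\end{theorem}

It follows from an isoperimetric inequality.
For $\cA\subseteq\cT_{n,g}$, let $\partial\cA$ be the set of elements of $\cA$ from which one flip leads out of $\cA$.

\begin{theorem}\label{thm:iso}
For every $g\ge0$ there is a constant $C$ such that, for all sufficiently large even $n$, every $\cA\subseteq\cT_{n,g}$ with $|\cA|\le|\cT_{n,g}|/2$ satisfies $|\partial\cA|\ge n^{-C}|\cA|$.
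\end{theorem}

\paragraph{Remark.}
Forgetting the root gives the same mixing bound for unrooted triangulations weighted by $1/|\mathrm{Aut}|$ and, by duality, for Whitehead moves on cubic maps.
The exponent $C$ is large and depends on $g$; we have not tried to optimise it.
We claim nothing for a genus growing with $n$, or for walks restricted to loopless or simple triangulations.

\medskip

Section \ref{sec:prelim} contains the definitions and the results we quote.
Section \ref{sec:sphere} dismantles triangulations of the sphere, and Section \ref{sec:genus} lowers the genus.
Both use modifications more general than flips, which we convert into flips in Section \ref{sec:flips}.
The two theorems are proved in Section \ref{sec:mixing}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Patches and triangulations}

A \emph{patch} is a finite set of oriented triangles in which some sides are glued in pairs, reversing the orientation.
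It is an oriented surface, whose boundary is formed by the unglued or \emph{free} sides.
Its \emph{size} $|Y|$ is its number of triangles.
A \emph{triangulation} is a patch without free sides.
It need not be connected, and its genus is the sum of the genera of its components.
It is \emph{spherical} if it is connected and of genus $0$.
Triangulations are taken up to isomorphism and are unrooted unless we say otherwise.
A \emph{root} is a distinguished side, or equivalently an oriented edge, and its triangle is the \emph{root triangle}.
Thus $Y$ has at most $3|Y|$ rootings.

A \emph{cap} is a triangle with two of its sides glued together.
The inner edges of caps are the only edges that cannot be flipped.
Given an edge $e$ of $Y$, we obtain $Y|e$ by ungluing $e$ and attaching a new cap to each of the two free sides.
If $e$ is not a loop, the surface is unchanged.
If $e$ is a loop, the surface is cut along $e$ and the two holes are filled with discs.

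Let $d(Y,Y')$ be the least $k$ such that one and the same patch can be obtained from each of $Y$ and $Y'$ by ungluing at most $k$ edges and discarding at most $k$ triangles that have become isolated.
This is a metric, and sizes at distance $k$ differ by at most $k$.
Moreover
\begin{equation}\label{eq:ball}
 \#\{Y' : d(Y,Y')\le k\}=O_k\big((|Y|+1)^k\big),
\end{equation}
because after the edges of $Y$ have been chosen only boundedly many choices remain.

We write $\poly(n)$ for any quantity bounded by a polynomial in $n$ that depends on $g$ only.

\subsection{Known results}

We use the following four facts. Throughout, $\rho=(12\sqrt3)^{-1/2}$.

\begin{itemize}
\item[(F1)] (Gao \cite{Gao91}.) For fixed $g$ and even $n\to\infty$, we have $|\cT_{n,g}|\sim c_g\, n^{5(g-1)/2}\rho^{-n}$ with $c_g>0$.

\item[(F2)] (Tutte \cite{Tut62}.) The number $s_k$ of rooted simple spherical triangulations with $2k$ faces satisfies $s_k\sim s\cdot k^{-5/2}(256/27)^k$ with $s>0$. Apart from the one with two faces, these are the 3-connected triangulations.

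\item[(F3)] (Caraceni and Stauffer \cite[Theorem 2]{CS23}.) For $k\ge3$, the uniform rooted simple spherical triangulations with $2k$ and $2k-2$ faces can be coupled so that, roots aside, the second is obtained from the first by \emph{collapsing} two adjacent triangles. This means deleting them and gluing in pairs the four sides left free.

\item[(F4)] (Hatcher \cite{Hat91}; see also \cite[Proposition 3.8]{FST08}.) Say that two connected patches with non-empty boundary have the same \emph{type} if they have the same genus, the same number of interior vertices and the same free sides, arranged in the same boundary cycles. Two patches of the same type are related by flips of interior edges.
\end{itemize}

\section{Dismantling triangulations of the sphere}\label{sec:sphere}

In this section all triangulations are spherical or empty, and all constants are absolute.
The \emph{weight} of a patch is $w(X)=\rho^{|X|}$.
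By (F1),
\begin{equation}\label{eq:tail}
 \sum_{j\ge M}|\cT_{j,0}|\,\rho^j=O(M^{-3/2}).
\end{equation}

\subsection{Networks and cores}

A \emph{network} is either empty or a patch that is a disc with two ordered free sides.
Non-empty networks are obtained by \emph{opening} a spherical triangulation at a root edge that is not a loop.
Their total weight is therefore finite, and we let $\delta$ be the total weight of all networks.
A network can be inserted between the two sides of any edge without changing the surface.

We write $T=H\oplus P$ if $T$ is obtained by opening $P$ and inserting it in an edge of $H$, with the convention $H\oplus\emptyset=\emptyset\oplus H=H$.
The pair $(H,P)$ does not determine $T$, but $T$ is determined once $H$ and $P$ are rooted.
Conversely, the pair is determined by $T$ and the two free sides of the network.
Hence, in size at most $N$, the relation $T=H\oplus P$ has $\poly(N)$ solutions $T$ for each pair $(H,P)$, and $\poly(N)$ solutions $(H,P)$ for each $T$.

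In a rooted spherical triangulation, a cycle of length one or two has a side that does not contain the root triangle.
We call this side a \emph{bubble}.
A \emph{decorated core} is a rooted simple triangulation, the \emph{core}, with a network inserted in each edge.

\begin{lemma}\label{lem:core}
A rooted spherical triangulation whose root triangle has three distinct vertices is a decorated core in exactly one way.
Its non-empty networks are bubbles.
\end{lemma}

\begin{proof}
If there is a cycle of length two, replace its bubble by an edge and apply induction.
Inserting a network in an edge of a decorated core gives again a decorated core.

Suppose there is no such cycle.
We claim that there is no loop either, so that the triangulation is its own core.
Otherwise take a loop with a largest bubble, and let $t$ be the triangle on its other side.
The root triangle is not $t$, so it lies beyond one of the two other sides of $t$.
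If these sides are loops, one of them has a larger bubble.
If not, they form a cycle of length two.
Both cases are contradictory.

For uniqueness, note that a core is simple, so every cycle of length at most two lies in one of the networks.
The triangles of the core are thus exactly those that lie in no bubble, and they determine the networks.
\end{proof}

\begin{lemma}\label{lem:piece}
Let $M\ge1$. Every spherical triangulation $T$ can be written as $H\oplus P$, with $P\ne\emptyset$, so that
\begin{itemize}
\item[(i)] $H=\emptyset$ or $|P|\ge M$;
\item[(ii)] $|P|\le3M$, or some rooting of $P$ is a decorated core whose networks have size less than $M$.
\end{itemize}
\end{lemma}

\begin{proof}
Root $T$, and suppose first that all bubbles have size less than $M$.
If the root triangle has three distinct vertices, Lemma \ref{lem:core} applies.
If not, the other triangles form at most three bubbles, and $|T|\le3M$.
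So $P=T$ satisfies (ii).

Otherwise let $B$ be a smallest bubble of size at least $M$.
Suppose $B$ is bounded by a loop.
Then it consists of one triangle and at most two smaller bubbles, so $|B|<2M$.
Together with the triangle on the other side of the loop it forms a network, and we let $P$ be this network with its two free sides glued.

Suppose finally that $B$ is bounded by a cycle of length two.
Then $B$ is itself a network. Let $P$ be obtained by gluing its free sides, and root $P$ at one of them.
The bubbles of $P$ are bubbles of $T$ strictly contained in $B$, so they have size less than $M$.
By the first paragraph, $P$ satisfies (ii).
\end{proof}

\subsection{The recursive procedure}

\begin{proposition}\label{prop:dismantle}
There is a constant $\kappa$ with the following property.
For each $N$, every spherical triangulation $T$ with $|T|\le N$ can be given a random finite sequence $T=X_0,X_1,\dots,X_\ell=\emptyset$, its \emph{dismantling}, such that $d(X_i,X_{i+1})\le\kappa$ and $|X_{i+1}|\le|X_i|$ for all $i$, and such that for every $X$
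\begin{equation}\label{eq:load}
 \sum_{|T|\le N} w(T)\,\Pr(X\text{ appears in the dismantling of }T)\le\poly(N)\,w(X).
\end{equation}
\end{proposition}

\begin{proof}
We construct sequences of lists of triangulations, in which empty entries are ignored.
To turn a list into a triangulation, fix in each spherical triangulation a non-loop edge, its entrance, and another edge, its exit.
Given a list $L$, open each entry but the first at its entrance and insert it in the exit of the preceding entry.
Call the result $\langle L\rangle$.

Our sequences go from $(T)$ to the empty list.
Two consecutive lists will consist of a common initial part followed by tails of at most two entries.
The two tails, seen as disjoint unions, will be at distance at most a constant $\kappa_0$, and the second will be no larger than the first.
This property is preserved when fixed entries are put in front of all the lists.
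It implies that consecutive triangulations $\langle L\rangle$ are at distance at most $\kappa=\kappa_0+8$.

Let $K(N)\ge1$ be the least factor that can replace $\poly(N)$ in \eqref{eq:load} for the sequences we construct.
Let $N_0$ be a large constant and $\kappa_0=2N_0$.
For $N<N_0$ we go from $(T)$ to the empty list in one step.
For $N\ge N_0$ we put
\[
 M=\lceil N^{3/4}\rceil,\qquad m=6M\le N^{4/5},
\]
and proceed in three stages.

\paragraph{Splitting off large pieces.}
Starting from $T_0=T$, use Lemma \ref{lem:piece} to write $T_i=T_{i+1}\oplus P_i$ until $T_{i+1}$ is empty.
For $H\ne\emptyset$, let $\lambda_i(H)$ be the total weight of the triangulations $T$ for which $T_i=H$.
If $T_{i+1}=H$, then $T_i$ is determined by a side of $H$ and a rooted triangulation of size at least $M$.
By \eqref{eq:tail}, the possible $T_i$ have total weight at most
\[
 3N\,w(H)\cdot O(M^{-3/2})\le \tfrac12\,w(H),
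\]
provided $N_0$ is large enough.
By induction $\lambda_i\le2^{-i}w$, and so $\sum_i\lambda_i\le2w$.
It follows that, for all $H$ and $P$, the triangulations $T$ for which $(H,P)$ is one of the pairs $(T_{i+1},P_i)$ have total weight at most
\begin{equation}\label{eq:pairs}
 \poly(N)\,w(H)\,w(P).
\end{equation}

\paragraph{Shrinking a piece.}
To each $P$ of size at most $N$ satisfying Lemma \ref{lem:piece}(ii) we attach a random sequence $P=Q_0,Q_1,\dots,\emptyset$.
Each step will be either a \emph{removal}, meaning that $Q_j=Q_{j+1}\oplus R$ with $|R|\le m$, or a collapse of two triangles.
We shall show that
\begin{equation}\label{eq:piece}
 \sum_P w(P)\,\Pr(Q\text{ appears in the sequence of }P)\le\poly(N)\,w(Q).
\end{equation}

If $|P|\le3M$, one removal takes us to $\emptyset$.
Otherwise we regard $P$ as a decorated core with networks of size less than $M$, and work in rounds.
If the core has at most four faces, the whole triangulation has size at most $m$ and we remove it.
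If the core has $2k\ge6$ faces, we draw the next core from the coupling (F3), conditionally on the present core.
The collapse destroys one edge of the core and merges four others in two pairs.
We remove in turn the network on the destroyed edge and one network from each pair, chosen without looking at the networks.
Then we collapse the two triangles.

The decorated cores whose core has $2k$ faces have total weight
\[
 Z_k=s_k\,\rho^{2k}\delta^{3k}.
\]
By (F2), $Z_k$ is of order $k^{-5/2}r^k$ for some $r>0$.
By Lemma \ref{lem:core} and \eqref{eq:tail}, $\sum_kZ_k$ is finite, so $r\le1$.
Hence $Z_{k'}=O(Z_k)$ uniformly for $k'\ge k$.

Let $\mu_k=w/Z_k$ be the normalised weight on these decorated cores.
Under $\mu_k$ the core is uniform and the networks are independent with law $w/\delta$, a law that is invariant under exchanging the two free sides.
A round makes sense whatever the sizes of the networks, and by (F3) it maps $\mu_k$ to $\mu_{k-1}$.
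The initial weights are dominated by $\sum_{k\le N}Z_k\mu_k$.
So a decorated core $\theta$ whose core has $2k$ faces is reached, between two rounds, with weight at most
\[
 \sum_{k'=k}^{N}Z_{k'}\,\mu_k(\theta)=O(N)\,w(\theta).
\]
Forgetting the root costs a factor of at most $3N$.
Every other term of the sequence is obtained from one of these, or from a small $P$, by at most three removals.
A removal multiplies the bound by $O(N)$, since the triangulations of the form $Q\oplus R$, over all $R$, have total weight $O(N)\,w(Q)$.
This proves \eqref{eq:piece}.

\paragraph{The recursion.}
For each $i$ we pass from the list $(T_i)$ to $(H,P)=(T_{i+1},P_i)$, and then run through the lists $(H,Q_j)$.
A collapse is a single step.
For a removal $Q=Q'\oplus R$ we pass from $(H,Q)$ to $(H,Q',R)$.
We then run through the lists $(H,Q',L)$, where $L$ follows an independent dismantling of $R$ constructed with the parameter $m$.
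This ends at $(H,Q')$.
All the steps are of the required kind.

By \eqref{eq:pairs} and \eqref{eq:piece}, a list $(H,Q)$ is reached in the second stage with weight at most $\poly(N)\,w(H)w(Q)$.
Now fix $H$, $Q'$ and $F$.
The weight with which a removal reaches a list $(H,Q',L)$ with $\langle L\rangle=F$ is at most
\[
 \sum_{|R|\le m}\poly(N)\,w(H)w(Q')w(R)\,\Pr(F\text{ appears in the dismantling of }R)
 \le \poly(N)\,K(m)\,w(H)w(Q')w(F).
\]
In that case $\langle H,Q',L\rangle=H\oplus(Q'\oplus F)$, and a given $X$ can be written in this form in $\poly(N)$ ways.
Therefore $K(N)\le N^cK(m)$ for a constant $c$.
As $m\le N^{4/5}$, induction gives $K(N)\le K_0N^{5c}$, where $K_0=\max_{N<N_0}K(N)$.
\end{proof}

\section{Lowering the genus}\label{sec:genus}

\begin{proposition}\label{prop:genus}
To each connected triangulation $T$ of genus $g\ge1$ one can attach a sequence of connected triangulations that starts at $T$ and ends in genus $g-1$, with the following properties.
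Each term has genus at most $g$ and size $|T|$ or $|T|+2$.
Consecutive terms are at distance at most $4$.
Any given $Y$ appears in the sequences of at most $\poly(|Y|)$ triangulations $T$.
\end{proposition}

\begin{proof}
If $T$ has a non-separating loop $a$, we take the sequence $T,\ T|a$ and apply \eqref{eq:ball}.
So assume that all loops are separating.

Fix a vertex $o$, and let the \emph{height} of a vertex be its distance to $o$.
An oriented edge is \emph{descending} if its head is lower than its tail, and an edge is \emph{horizontal} if its ends have the same height.
Let $e$ be a descending edge with head $v\ne o$.
Turn around $v$, starting from $e$ and sweeping the corners on its left, and let $\sigma(e)$ be the first descending edge leaving $v$ that is met.
The edges $e,\sigma(e),\sigma^2(e),\dots$ form a path $\gamma(e)$ to $o$, the leftmost geodesic starting with $e$.

\paragraph{Choosing a cycle.}
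We use homology modulo $2$, in which a simple cycle is trivial exactly when it is separating.
Consider the cycles of the following two kinds, where $e$ and $f$ are descending edges:
\begin{itemize}
\item[(1)] $\gamma(e)+\gamma(f)$, where $e$ and $f$ have the same tail;
\item[(2)] $a+\gamma(e)+\gamma(f)$, where the tails of $e$ and $f$ are distinct and joined by a horizontal edge $a$.
\end{itemize}
Together with the loops, they span the cycle space.
To see this, choose a descending edge $e_v$ leaving each $v\neq o$, and put $\gamma_v=\gamma(e_v)$ and $\gamma_o=0$.
Every cycle is the sum of the cycles $a+\gamma_u+\gamma_v$ over its edges $a=uv$.
If $a$ is horizontal, this term is a loop or is of kind (2).
If $a$ descends from $u$ to $v$, it equals $(\gamma(a)+\gamma_u)+(\gamma(\sigma(a))+\gamma_v)$, where the second bracket is absent if $v=o$.

Since $g\ge1$, some cycle of kind (1) or (2) is non-trivial.
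Choose one for which the height of the tails is minimal.
Let $e_1,\dots,e_\ell$ and $f_1,\dots,f_\ell$ be the edges of $\gamma(e)$ and $\gamma(f)$ up to the first vertex they share after leaving their tails.
What remains of the two paths is zero or a lower cycle of kind (1), and so is trivial.
Hence the edges $e_j$ and $f_j$, together with $a$ in case (2), form a simple non-separating cycle.

\paragraph{Closing it up.}
Put $T_0=T$ in case (1) and $T_0=T|a$ in case (2).
For $1\le i\le\ell$, obtain $T_i$ from $T_{i-1}$ by ungluing $e_i$ and $f_i$, and then gluing
\begin{itemize}
\item the left side of $e_i$ to the right side of $f_i$, which gives an edge $e_i'$;
\item the left side of $f_i$ to the right side of $e_i$, which gives an edge $f_i'$.
\end{itemize}
Our sequence is $T,T_0,\dots,T_\ell$. The claims on sizes and distances are clear.

Ungluing all the $e_j$ and $f_j$ in $T_0$ gives a connected surface of genus $g-1$ with two boundary cycles.
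One consists of the left sides of the $e_j$ and the right sides of the $f_j$, and the other of the remaining sides.
We obtain $T_i$ from this surface by folding $i$ pairs of sides on each boundary, starting from the top, and gluing what is left of the two boundaries to each other.
So $T_i$ is connected, and its genus is $g$ for $i<\ell$ and $g-1$ for $i=\ell$.

\paragraph{Recovering $T$.}
Let $1\le i<\ell$.
Only corners of equal height have been identified, so the vertices of $T_i$ inherit heights from $T$.
In case (2) we give the inner vertex of each new cap the height of its neighbour plus one.
Heights change by at most one along each edge, and $o$ is the only vertex of height $0$.
Every other vertex is still the tail of a descending edge; for the modified vertices this edge is some $e'_j$, some $f'_j$, or $e_{i+1}$.
The inherited heights are therefore the distances to $o$ in $T_i$.

For $j<i$, the corners on the left between $e'_j$ and $e'_{j+1}$ in $T_i$ are the corners on the left between $e_j$ and $e_{j+1}$ in $T$.
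No descending edge leaves the vertex in this sector, so $\sigma(e'_j)=e'_{j+1}$ in $T_i$.
In the same way $\sigma(f'_j)=f'_{j+1}$.
Thus $T_i$, together with $o$, $e'_1$, $f'_1$ and $i$, determines all the reglued edges, and hence $T_0$.
Finally $T$ is within distance $4$ of $T_0$, and $T_\ell$ is within distance $2$ of $T_{\ell-1}$.
The last claim now follows from \eqref{eq:ball}.
\end{proof}

\section{From bounded modifications to flips}\label{sec:flips}

The triangulations met so far vary in size and genus.
We now complete them to connected triangulations of size $n$ and genus $g$, and join the completions by flips.
In this section $n$ is large, and \emph{bounded} means bounded independently of $n$.
A path of flips \emph{stays near} $Y$ if all its terms are at bounded distance from $Y$.
Its length will not matter.

\subsection{Paddings}

Choose some triangles of a triangulation $Y$.
Take a patch $\Pi$ with no closed component, whose boundary consists of one cycle of three free sides for each chosen triangle.
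Delete the chosen triangles, and let each cycle take over the gluings of its triangle, in the same cyclic order.
The result is a \emph{padding} of $Y$.
It is \emph{full} if it is connected and has size $n$ and genus $g$.

A padding does not identify vertices of $Y$, and a padding of a padding is a padding.
Inserting a network in an edge is also a padding, since the network and an adjacent triangle form a disc with three free sides.

By Euler's formula, a component of $\Pi$ with $b$ boundary cycles, genus $h$ and $j$ interior vertices increases the size by
\[
 4(b-1)+4h+2j.
\]
This vanishes only when the component is a single triangle.
So if $n-|Y|$ is bounded, the other components of $\Pi$ have bounded total size, and every full padding is at bounded distance from $Y$.
The formula also shows that a triangulation $Y$ with $c$ components and genus at most $g$ has a full padding whenever $n-|Y|\ge4(c-1)+4g$.

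\begin{lemma}\label{lem:pad}
If $n-|Y|$ is bounded, any two full paddings of $Y$ are joined by a path of flips that stays near $Y$.
\end{lemma}

\begin{proof}
Regard every triangle of $Y$ as chosen, and call it \emph{active} if its component of $\Pi$ is not a single triangle.
Let $t$ be active, and let $t'\ne t$ share an edge with $t$.
Glue the components of $\Pi$ at $t$ and $t'$, which may coincide, along this edge.
This gives a connected patch of bounded size, in which the two boundary cycles have merged into one of length four.
Another patch of the same type consists of the single triangle $t$, glued to a patch with a boundary cycle of length three at $t'$.
By (F4), flips inside the patch lead to a full padding in which $t$ is inactive and no triangle other than $t'$ has become active.

Fix a target triangle in each component of $Y$.
Apply this operation along spanning trees of the dual graph, from the leaves to the targets.
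At the end only the targets can be active.
The part of $\Pi$ attached to them is connected, because the padding is, and its type is determined by $n$, $g$ and $Y$.
A last application of (F4) proves the lemma.
\end{proof}

Write $Y\approx Y'$ if some full padding of $Y$ is joined to some full padding of $Y'$ by a path of flips that stays near $Y$.
By Lemma \ref{lem:pad}, the choice of the paddings is irrelevant, and we may chain a bounded number of such relations.

\begin{lemma}\label{lem:cut}
Let $Y$ have $c$ components and genus at most $g$, and suppose that $n-|Y|$ is bounded and at least $4c+4g+12$.
Then $Y\approx Y|e$ for every edge $e$.
\end{lemma}

\begin{proof}
Suppose first that $e$ is not a loop; here we only need $n-|Y|\ge4c+4g-2$.
Take a connected padding $Y_1$ of $Y$ with size $n-2$ and genus $g$.
We work in its dual cubic map, where a flip slides the end of an edge past a vertex, and a cap is a vertex with a loop.
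The edge $pq$ dual to $e$ has different faces on its two sides.
Subdivide it by a vertex $z$, and join $z$ to a new cap.
This inserts a network of size two, so it gives a full padding of $Y$.

Regard $z$ as the point where the edge $pz$ is attached to the path from $q$ to the new cap.
Slide this point along one of the two faces bordering $pz$.
As the two faces are different, it arrives at $p$, and then moves onto the edge $pz$ itself, which turns $z$ into a cap.
The result is $Y_1|e$, a full padding of $Y|e$.
At all times the map differs from $Y_1|e$ only in the position of $z$, so the path stays near $Y$.

Suppose now that $e$ is a loop.
Let $Y'$ be the padding of $Y|e$ in which the two new caps are replaced by a cylinder without interior vertices.
Then $Y'$ is also obtained from $Y$ by ungluing $e$ and inserting a cylinder with one free side at each end and two interior vertices.
Another cylinder of this type is a chain of three annuli, each made of two triangles and bounded by two loops.
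Let $Y''$ be the result of inserting that one instead.
Placing further padding outside the cylinder and using (F4), we get $Y|e\approx Y'\approx Y''$.

Choose in each annulus one of the two edges joining its two vertices, and call these edges $b_1,b_2,b_3$.
They form a path through four distinct vertices, so none of them has become a loop when they are cut in turn.
By the first case, $Y''\approx Y''|b_1|b_2|b_3$.
In the latter triangulation the cylinder has become a strip of six triangles with six caps attached, which is a network inserted in $e$.
So it is a padding of $Y$, and $Y|e\approx Y$.
\end{proof}

\begin{proposition}\label{prop:edit}
For all $g$ and $k$ there is a constant $A$ such that the following holds for every fixed $B\ge A$.
Let $Y$ and $Y'$ have genus at most $g$, at most two components, and sizes in $[n-B,n-A]$, and let $d(Y,Y')\le k$.
Then both have full paddings, and every full padding of $Y$ is joined to every full padding of $Y'$ by a path of flips that stays near $Y$.
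\end{proposition}

\begin{proof}
Let $W$ be the common patch in the definition of $d(Y,Y')$, with a cap attached to each free side.
In $Y$, apply the operation $\,\cdot\,|e$ successively to the at most $k$ edges that are unglued.
Each application adds two triangles and at most one component, and does not increase the genus.
So Lemma \ref{lem:cut} applies throughout if $A$ is large in terms of $g$ and $k$.

We obtain $Y\approx W\sqcup Z$, where $Z$ consists of the discarded triangles, each with three caps.
A full padding of $W\sqcup Z$ is also a full padding of $W$, since $Z$ can be absorbed in $\Pi$.
Hence $Y\approx W$, and likewise $Y'\approx W$.
Lemma \ref{lem:pad} concludes the proof.
\end{proof}

\subsection{Making room and moving the root}

\begin{lemma}\label{lem:room}
Fix $j\ge1$, and let $T$ be connected, of size $n$ and genus $g$.
A bounded number of flips transform $T$ into a full padding of a connected triangulation $T^-$ of size $n-2j$ and genus $g$.
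\end{lemma}

\begin{proof}
There are $n/2+2-2g$ vertices and their degrees add up to $3n$.
So at least $n/14-O(1)$ vertices have degree at most six.
Each of them is an interior vertex of a connected patch formed by eight triangles of $T$.
Each such patch meets a bounded number of the others, so we can select $j$ disjoint ones.

For each selected patch there is a patch of six triangles with the same genus and boundary, and with one interior vertex fewer.
Substituting these defines $T^-$.
Dividing one of the six triangles into three gives a patch of the original type, so (F4) applies.
\end{proof}

\begin{lemma}\label{lem:root}
Any two rootings of a connected triangulation $T$ with $|T|\ge4$ are joined by a path of flips that stays near $T$.
\end{lemma}

\begin{proof}
Suppose the duals of two edges form a path through three distinct triangles.
Then the two edges are the diagonals of a triangulated pentagon.
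Five alternating flips restore the triangulation and exchange the two edges.
Flipping the root edge twice can reverse its orientation.
Since the dual graph is connected and has at least four vertices, these moves connect all rootings at flippable edges.

If the root is the inner edge of a cap, flip the third side of the cap.
The root edge is now flippable.
Move the root to the edge just created, and flip that edge back.
\end{proof}

\section{Mixing time}\label{sec:mixing}

\paragraph{Proof of Theorem \ref{thm:iso}.}
Let $\kappa\ge4$ be an even constant for which Proposition \ref{prop:dismantle} holds.
Let $A$ be an even constant given by Proposition \ref{prop:edit} for $k=\kappa$, and put
\[
 n'=n-A-2g-\kappa,\qquad B=A+2g+2\kappa.
\]
Let $T$ and $T'$ be independent uniform elements of $\cT_{n,g}$.
By (F1), each unrooted triangulation underlies $T$ with probability at most $\poly(n)\rho^n$.
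We construct a random path of flips from $T$ to $T'$.

By Lemma \ref{lem:room} we pass from $T$ to a full padding of a triangulation $T^-$ of size $n'$.
By \eqref{eq:ball}, $T^-$ takes each value with probability at most $\poly(n)\rho^n$.
Next we apply Proposition \ref{prop:genus} $g$ times.
This gives a sequence from $T^-$ to a spherical triangulation $S$, with all sizes in $[n',n'+2g]$.
Any given $Y$ appears in this sequence with probability at most $\poly(n)\rho^n$.
In particular the law of $S$ is bounded by $\poly(n)\,w$.
By Proposition \ref{prop:dismantle} with $N=n$,
\begin{equation}\label{eq:visit}
 \Pr(X\text{ appears in the dismantling of }S)\le\poly(n)\,\rho^{|X|}.
\end{equation}
Independently, we do the same with $T'$ and obtain $T'^-$, $S'$ and a dismantling of $S'$.

We now go from $S$ to $S'$ through disjoint unions $X\sqcup X'$.
Here $X$ runs forwards through the dismantling of $S$, and $X'$ runs backwards through that of $S'$.
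We advance $X$ if $|X|+|X'|>n'$, and we advance $X'$ otherwise; once one sequence is exhausted, we advance the other.
Sizes are monotone along both sequences and change by at most $\kappa$ at each step.
So the total size stays in
\[
 [n'-\kappa,\ n'+2g+\kappa]=[n-B,\ n-A].
\]
A given $Y$ is of the form $X\sqcup X'$ in at most two ways.
By \eqref{eq:visit} and independence, it appears with probability at most $\poly(n)\rho^{|Y|}\le\poly(n)\rho^n$.

Altogether we have a sequence from $T^-$ to $T'^-$ in which each $Y$ appears with probability at most $\poly(n)\rho^n$, and whose consecutive terms satisfy the hypotheses of Proposition \ref{prop:edit}.
That proposition and Lemma \ref{lem:room} give a path of flips from $T$ to some rooting of $T'$.
Lemma \ref{lem:root} then corrects the root.

Every term of the resulting path is at bounded distance from a term of the sequence.
By \eqref{eq:ball} and (F1), each $U\in\cT_{n,g}$ therefore satisfies
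\[
 \Pr(U\text{ lies on the path})\le\poly(n)\,\rho^n\le\frac{\poly(n)}{|\cT_{n,g}|}.
\]
Let $\pi(\cA)\le1/2$.
With probability at least $\pi(\cA)/2$ we have $T\in\cA$ and $T'\notin\cA$, and then the path meets $\partial\cA$.
Hence $\pi(\cA)/2\le\poly(n)\,\pi(\partial\cA)$. \qed

\paragraph{Proof of Theorem \ref{thm:main}.}
Let $p(x,y)$ be the transition probabilities.
Each flip has probability at least $1/(3n)$.
By Theorem \ref{thm:iso} the conductance $\Phi$ of the walk is at least $1/\poly(n)$.
The inequality $1-\lambda_2\ge\Phi^2/2$ of Sinclair and Jerrum \cite{SJ89} gives the required bound on the second largest eigenvalue $\lambda_2$.

For the negative eigenvalues we use closed walks of odd length, as in \cite{DS91}.
For $n\ge6$, every $x\in\cT_{n,g}$ contains a triangulated pentagon, formed by three distinct triangles, in which neither diagonal is the root edge.
Five flips give a closed walk $x=x_0,x_1,\dots,x_5=x$.
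For any real function $f$,
\[
 4f(x)^2=\Big(\sum_{i=0}^4(-1)^i\big(f(x_i)+f(x_{i+1})\big)\Big)^2\le5\sum_{i=0}^4\big(f(x_i)+f(x_{i+1})\big)^2 .
\]
Each transition occurs in at most $\poly(n)$ of these walks.
If $f$ is an eigenfunction with eigenvalue $\lambda$, summing over $x$ gives
\[
 \sum_xf(x)^2\le\poly(n)\sum_{x,y}p(x,y)\big(f(x)+f(y)\big)^2=2\,\poly(n)\,(1+\lambda)\sum_xf(x)^2 .
\]
Thus $1+\lambda\ge1/\poly(n)$, which completes the proof of (a).

By (a) and the symmetry of $p$, the total variation distance after $t$ steps is at most $\frac12|\cT_{n,g}|^{1/2}\exp(-t\,n^{-C})$.
Since $\log|\cT_{n,g}|=O(n)$ by (F1), part (b) follows after increasing $C$. \qed

\end{document}
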